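\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\lin}{\mathrm{lin}}

\begin{document}
\title{The optimal index for conservation laws with small viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study symmetric hyperbolic-parabolic conservation laws in $\R^d$, $d\ge2$, with the Shizuta-Kawashima condition and viscosity of size $\e$. The classical theory gives global solutions for data of size $\e$ in $H^N$. Cai, Lai, Zhang and Zhou conjectured that for almost all such systems $\e$ can be replaced by $\e^\theta$ with $\theta<1$, and asked whether the optimal index $\theta$ is $\frac12$. We prove the conjecture for this class, with an exact criterion: for some $\theta<1$ all solutions of size $\e^\theta$ are global and follow the linear flow if and only if the non-dispersive waves satisfy a null condition. We also find the optimal index for two systems in $\R^3$. For compressible magnetohydrodynamics near a nonzero constant field it is $\frac7{12}$, unless the sound and Alfv\'en speeds coincide, when it is $\frac12$. For isotropic viscoelasticity it is $\frac12$. No weight, symmetry or extra smallness of the vorticity is assumed.
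\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for viscous conservation laws near the constant state $U=0$,
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_tU+\partial_jf^j(U)=\e\,\partial_j\big(B^{jk}(U)\partial_kU\big)&&\text{in }(0,\infty)\times\R^d,\\
&L^j\partial_jU=0,\qquad U|_{t=0}=U_0.
\end{aligned}\right.
\end{equation}
Here $U\in\R^n$, $d\ge2$, $0<\e\le1$, and repeated indices are summed. The coefficients are smooth and independent of $\e$, and $f^j(0)=0$. The constant matrices $L^j$, which may vanish, allow for a constraint such as the solenoidality of a magnetic field. We call $U$ \emph{constrained} if $L^j\partial_jU=0$; all data are constrained. Put $\cN(\xi)=\ker(\xi_jL^j)$. Our assumptions are the usual ones.

\smallskip
\noindent\textbf{(H1)} The vector $\xi_jf^j(U)$ and the columns of $\xi_jB^{jk}(U)$ lie in $\cN(\xi)$.

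\smallskip
\noindent\textbf{(H2)} There is a change of unknowns $V=(V_1,V_2)=\Phi(U)$, $\Phi(0)=0$, such that for constrained $U$, multiplication by $A^0(V)D\Phi(U)$ turns \eqref{sys} into
\begin{equation}\label{normal}
A^0(V)\partial_tV+A^j(V)\partial_jV=\e\big(0,\ b^{jk}(V)\partial_j\partial_kV_2+g(V,\nabla V)\big),
\end{equation}
and \eqref{normal} propagates the constraint. The matrices $A^0,A^j$ are symmetric, $A^0$ is positive definite and block diagonal, $b^{jk}\partial_j\partial_k$ is strongly elliptic, and $g$ is quadratic in $\nabla V$.

\smallskip
After linear changes of unknowns, $A^0(0)=D\Phi(0)=I$. Let $A(\xi)=\xi_jA^j(0)$, and let $P$ be the projection on the second block.

\smallskip
\noindent\textbf{(H3)} For $\xi\ne0$, no eigenvector of $A(\xi)$ lies in $\cN(\xi)\cap\ker P$.

\smallskip
For fixed $\e$, global existence near equilibrium goes back to Matsumura-Nishida \cite{MN} for gas dynamics. The general theory, with the normal form (H2) and the condition (H3), is due to Kawashima and Shizuta \cite{Ka,SK,KS}; see also Serre \cite{Se} and the recent work of Adogbo \cite{Ad}. In this theory the viscosity alone absorbs the nonlinearity, so the data have size $O(\e)$.

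Cai-Lai-Zhang-Zhou \cite{CLZZ} call $\theta$ the \emph{index} when the data have size $\e^\theta$. For the compressible Navier-Stokes equations in $\R^3$ they reached the size $\e^{1/2}/\ln\e^{-1}$ for the acoustic part, in a norm containing rotation fields, with a solenoidal part of size $\e$. They conjectured that the index can be lowered below $1$ for almost all systems of Kawashima type, and asked whether its optimal value is $\frac12$. Compressible elasticity and compressible magnetohydrodynamics (MHD) are among their examples.

Data much larger than the viscosity have been treated for special equations in weighted spaces, notably incompressible MHD \cite{HXY,CL,WZ} and viscous wave equations \cite{JS}. For compressible MHD, Gao-Hu-Peng-Wu \cite{GHPW} obtain bounds that are uniform in some dissipation coefficients while the others stay fixed. We know of no earlier result with index below $1$ for compressible MHD or for the general system \eqref{sys}.

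Fix an integer $N>\frac d2+2$. Small data in $H^N$ give a unique local solution, which continues as long as its $H^N$ norm stays small \cite{Ka}. Let $U_\lin$ solve the linearized system with the same data. We call $\theta$ \emph{admissible} if there are $\delta,C>0$ such that, whenever $0<\e\le1$ and $\|U_0\|_{H^N}\le\delta\e^\theta$, the solution is global and
\begin{align}
\|U\|_{L^\infty(\R_+;H^N)}+\e^{\frac12}\|\nabla U\|_{L^2(\R_+;H^{N-1})}&\le C\|U_0\|_{H^N},\label{stab}\\
\|U-U_\lin\|_{L^\infty(\R_+;L^2)}&\le C\e^{-\theta}\|U_0\|_{H^N}^2.\label{close}
\end{align}
The \emph{optimal index} $\theta_*$ is the infimum of the admissible $\theta$.

Let $Q^j=\frac12D^2f^j(0)$. The waves that travel at a fixed velocity $v\in\R^d$ without dispersing have their Fourier transforms in
\[
E_v(\xi)=\{r\in\cN(\xi):A(\xi)r=(v\cdot\xi)r\}.
\]
This space is trivial for a.e.\ $\xi$ unless $\tau-v\cdot\xi$ divides $\det(\tau-A(\xi))$. The \emph{null condition} requires that for every $v$ and a.e.\ $(\xi,\zeta)$,
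\begin{equation}\label{null}
(\xi_j+\zeta_j)\,Q^j\big(E_v(\xi),E_v(\zeta)\big)\perp E_v(\xi+\zeta).
\end{equation}

Our proof has two main ingredients. First, a wave of frequency $k\le\e^{-1}$ is damped in time $(\e k^2)^{-1}$, and until then it is a superposition of inviscid linear waves. This reduces global existence to one trilinear estimate for a constant coefficient hyperbolic system. Second, every interaction gains a power of the time, by dispersion or by transversality, except those removed by \eqref{null}.

The use of dispersion to reach large data is familiar from low Mach number and rotating flows \cite{Da,CDGG}. Resonances in fast singular limits were analyzed by Schochet \cite{Sc}, and the special role of hyperplanes in the characteristic variety appears in Joly-M\'etivier-Rauch \cite{JMR}. We use the variation spaces of \cite{KT,HHK}. Our lower bounds combine Knapp's wave packets with the relative entropy method of Dafermos and DiPerna \cite{Df}.

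Our main results are the following.

\begin{thm}\label{T1}
Assume \textup{(H1)--(H3)}. Then $\theta_*<1$ if and only if \eqref{null} holds. If \eqref{null} fails, then $\theta_*=1$, and there are $Z\in H^\infty$ and $c_0,C_0>0$ such that for $C_0\e\le\alpha\le c_0$ the solution with data $\alpha Z$ satisfies $\|U(t)-U_\lin(t)\|_{L^2}\ge c_0\alpha$ at some time.
\end{thm}

We say that \emph{norm inflation occurs at index $\theta$} if for every $R$ there is $C_R$ with the following property. For all small $\e$, some Schwartz data with $0<\|U_0\|_{H^N}\le C_R\e^\theta$ give $\|U(t)\|_{H^N}\ge R\|U_0\|_{H^N}$ at some time. Then \eqref{stab} itself fails for every smaller index.

Consider the compressible MHD system in $\R^3$,
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u-H\otimes H)+\nabla\big(p(\rho)+\tfrac12|H|^2\big)=\e(\mu_1\Delta u+\mu_2\nabla\dv u),\\
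&\partial_tH-\nabla\times(u\times H)=-\e\mu_3\nabla\times(\nabla\times H),\qquad\dv H=0,
\end{aligned}\right.
\end{equation}
with $\mu_1,\ \mu_1+\mu_2,\ \mu_3>0$, $p'(1)>0$ and $p''(1)\ge0$. Put $U=(\rho-1,\rho u,H-e_3)$. The Alfv\'en speed is $1$ and the sound speed is $c_s=\sqrt{p'(1)}$.

\begin{thm}\label{T2}
For \eqref{mhd},
\[
\theta_*=\tfrac7{12}\quad\text{if }c_s\ne1,\qquad\theta_*=\tfrac12\quad\text{if }c_s=1.
\]
The index $\frac7{12}$ itself is admissible. In both cases norm inflation occurs at index $\theta_*$.
\end{thm}

Consider also viscoelasticity in $\R^3$, in Lagrangian coordinates,
\begin{equation}\label{el}
\partial_tG=\nabla u,\qquad\partial_tu-\dv DW(I+G)=\e(\mu_1\Delta u+\mu_2\nabla\dv u),\qquad\nabla\times G=0.
\end{equation}
We assume that the acoustic tensor of $W$ at $I$ is $c_2^2|\xi|^2I+(c_1^2-c_2^2)\xi\otimes\xi$, with $c_1>c_2>0$.

\begin{thm}\label{T3}
For \eqref{el}, every $\theta>\frac12$ is admissible. If $D^3W(I)(\omega\otimes\omega)^3\ne0$ for some $\omega$, then $\theta_*=\frac12$ and norm inflation occurs at index $\frac12$.
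\end{thm}

\begin{rem}
For $n\ge2$, the null condition holds for almost all systems. Indeed, having a complex linear factor is a Zariski closed condition on $\det(\tau-A(\xi))$. It fails for $A(\xi)=\xi_1\operatorname{diag}(1,\dots,n)+\xi_2(1)_{i,j}$, whose characteristic polynomial has degree one in $\xi_2$ with coprime coefficients. The compressible Navier-Stokes system is exceptional. There the interaction in \eqref{null} with $v=0$ is the incompressible Euler nonlinearity, in agreement with the restriction on the solenoidal part in \cite{CLZZ}. A background magnetic field removes this restriction.
\end{rem}

\begin{rem}
Our lower bounds show loss of stability, not blow-up, and weighted data may allow smaller indices. The list in \cite{CLZZ} also contains damped, kinetic and non-resistive models. These lie outside \textup{(H1)--(H3)} and are not treated here.
\end{rem}

Admissibility is proved by a bootstrap. Let $\Lambda$ be the dyadic number in $[\e^{-1},2\e^{-1})$. For $k\in2^{\mathbb Z}$, let $P_k$ be the sharp Fourier projection on $k/2<|\xi|\le k$. Put $U^l=\sum_{k\le\Lambda}P_kU$ and $U^h=U-U^l$.

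\medskip
\noindent\textbf{Bootstrap assumptions.} On $[0,T]$, with the norms $\|\cdot\|_k$ of \eqref{knorm} and a large constant $M$,
\begin{gather}
X_{\rm hi}:=\|U\|_{L^\infty H^N}+\|U^h\|_{L^2H^N}\le M^2\|U_0\|_{H^N},\tag{BA1}\\
X_{\rm lo}:=\Big(\sum_{k\le\Lambda}\langle k\rangle^{2N}\|P_kU\|_k^2\Big)^{\frac12}\le M\|U_0\|_{H^N}.\tag{BA2}
\end{gather}
We shall improve both bounds by a factor $2$. Throughout, $X=X_{\rm hi}+X_{\rm lo}$, $\|\cdot\|$ is the $L^2(\R^d)$ norm, $D=-i\nabla$, and implicit constants are independent of $\e$ and $T$.

\section{Preliminaries}

\subsection{The linearized system}

Let $B(\xi)=\operatorname{diag}(0,b^{jk}(0)\xi_j\xi_k)$. By (H2), the matrices $A(\xi)$ and $B(\xi)$ agree on $\cN(\xi)$ with $\xi_jDf^j(0)$ and $\xi_j\xi_kB^{jk}(0)$. By (H1), they preserve $\cN(\xi)$. Thus \eqref{sys} reads
\begin{equation}\label{duh}
\partial_tU+iA(D)U+\e B(D)U=\mathcal F(U),
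\end{equation}
where
\[
\mathcal F(U)=-\partial_j\big[f^j(U)-Df^j(0)U-\e(B^{jk}(U)-B^{jk}(0))\partial_kU\big]
\]
is constrained. Put $\fm(\xi)=\min(|\xi|,\Lambda)$ and $w(\xi)=\e\fm(\xi)^2/|\xi|\le2$. The following is the construction of \cite{SK}, restricted to the complexified space $\cN(\xi)$.

\begin{lem}\label{Lcomp}
There is a bounded measurable real skew-symmetric matrix $K(\xi)$, homogeneous of degree $0$, such that for $r\in\cN(\xi)$
\begin{equation}\label{comp}
\big\langle[K(\xi),A(\xi/|\xi|)]r,r\big\rangle+|Pr|^2\ge c|r|^2.
\end{equation}
Moreover, for such $r$ and $t\ge0$,
\begin{equation}\label{decay}
|e^{-t(iA(\xi)+\e B(\xi))}r|\lesssim e^{-c\e\fm(\xi)^2t}|r|.
\end{equation}
\end{lem}

\begin{proof}
For a unit vector $\omega$, let $A(\omega)=\sum\lambda_i\Pi_i$ be the spectral decomposition, and set $K=\sum_{i\ne j}(\lambda_i-\lambda_j)^{-1}\Pi_iP\Pi_j$. The left side of \eqref{comp} at $\omega$ equals $\sum|P\Pi_ir|^2$. Since $\Pi_ir\in\cN(\omega)$, this is positive for $r\ne0$ by (H3). The set $\{(\xi,r):r\in\cN(\xi)\}$ is closed, so the same $K$ works near $\omega$. A finite cover of the sphere gives \eqref{comp}.

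Along the linear flow, $\frac d{dt}|r|^2\le-c\e|\xi|^2|Pr|^2$. Since $\e\fm\le2$, we also have
\[
-\frac d{dt}w\langle iKr,r\rangle\le-c\e\fm^2|r|^2+\e\fm^2|Pr|^2+C\e\fm|\xi||Pr||r|.
\]
Adding a small multiple of the second inequality to the first gives \eqref{decay}.
\end{proof}

We next divide the roots of $\det(\tau-A(\xi))$ into \emph{branches}. Each linear factor gives a \emph{flat} branch $\lambda=v\cdot\xi$. Now remove the zeros of the discriminant of the square-free part of this polynomial. What remains of $\R^d$ is a finite union of connected open cones, on each of which the distinct roots are analytic. Each root on such a cone that is not flat is a \emph{dispersive} branch. Its Hessian is not identically zero, since otherwise it would be linear by homogeneity and would give a linear factor.

All branches and their derivatives are semialgebraic. We use two standard facts \cite{BCR}: a semialgebraic function satisfies a nontrivial polynomial equation, and the sets of a semialgebraic family have a bounded number of connected components.

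\subsection{Function spaces}

For a right-continuous function $u$ on a time interval $I$, let
\[
[u]_I^2=\sup_{t_0<\dots<t_J\in I}\sum_j\big\|e^{it_{j+1}A(D)}u(t_{j+1})-e^{it_jA(D)}u(t_j)\big\|^2,\quad
\|u\|_{V(I)}=\sup_I\|u\|+[u]_I.
\]
Let $\mathcal I_k$ be the partition of $[0,T)$ into half-open intervals by the multiples of $(\e k^2)^{-1}$. These partitions are nested. Define
\begin{equation}\label{knorm}
\|u\|_k^2=\|u\|_{L^\infty L^2}^2+\e k^2\|u\|_{L^2L^2}^2+\sum_{I\in\mathcal I_k}[u]_I^2\ \sim\sum_{I\in\mathcal I_k}\|u\|_{V(I)}^2.
\end{equation}
The equivalence holds because $\sup_I\|u\|$ is at most $[u]_I$ plus the mean of $\|u\|$ over $I$, and only the last interval can be short.

A \emph{wave on the branch $\lambda$} is a function with Fourier support in the cone of $\lambda$, normed by $V(I)$ with $A(D)$ replaced by $\lambda(D)$. The spectral projections of $A(D)$ split $u$ into finitely many waves of norm at most $\|u\|_{V(I)}$. Bounded matrix Fourier multipliers act boundedly on the waves of a given branch.

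\begin{lem}\label{Ltr}
Let $q>2$. A linear $L^q_tL^\infty_x$ estimate, or a bilinear $L^q_tL^2_x$ estimate, for free waves $e^{-it\lambda(D)}\varphi$ extends to all waves with the same Fourier supports. The norm $\|\varphi\|$ is replaced by the norm of the wave, and the constant is multiplied by $C_q$.
\end{lem}

\begin{proof}
We use the embedding $V^2\subset U^q$ of \cite{KT,HHK}. It states that a right-continuous Hilbert-valued function with supremum and $2$-variation at most $1$ is a sum $\sum c_jg_j$, where $\sum|c_j|\le C_q$ and each $g_j$ is a step function $\sum_J1_J\varphi_J$ with $\sum_J\|\varphi_J\|^q\le1$. For step functions, sum the $q$th power of the free estimate over the steps, or over pairs of steps.
\end{proof}

\subsection{Some useful inequalities}

\noindent\textbf{(1) Strichartz estimates.} Let $q>2$, and let $\chi\ge0$ satisfy $\chi\gtrsim1$ on $\operatorname{supp}\widehat\varphi$. The $TT^*$ argument and the Hardy-Littlewood-Sobolev inequality give
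\begin{equation}\label{TT}
\sup_x\Big|\int e^{i(x\cdot\xi-t\lambda)}\chi\,d\xi\Big|\le\beta^2|t|^{-\frac2q}
\quad\Longrightarrow\quad\|e^{-it\lambda(D)}\varphi\|_{L^qL^\infty}\lesssim\beta\|\varphi\|.
\end{equation}

\begin{lem}\label{Lstr}
There is $q\in(2,\infty)$ such that on every dispersive branch
\begin{equation}\label{str}
\|e^{-it\lambda(D)}P_k\varphi\|_{L^qL^\infty}\lesssim k^{\frac d2-\frac1q}\|\varphi\|.
\end{equation}
\end{lem}

\begin{proof}
By scaling, take $k=1$. Let $\chi$ be the indicator of the part of the cone in the unit ball. Choose a direction $e$ with $\psi=\partial_e^2\lambda\not\equiv0$. Then $\sum_ja_j(\xi)\psi^j=0$ for some polynomials $a_j$, and after dividing by a power of $\psi$ we have $a_0\not\equiv0$.

For $0<s\le1$, the set $\{|\psi|<s\}$ lies in $\{|a_0|\le Cs\}$, so it has measure $O(s^\gamma)$ for some $\gamma>0$. The remaining set meets each line parallel to $e$ in boundedly many intervals. On each of them, van der Corput's lemma \cite{St} bounds the integral by $C(s|t|)^{-1/2}$. For $|t|\ge1$ take $s=|t|^{-1/2}$, and apply \eqref{TT}.
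\end{proof}

\noindent\textbf{(2) Transversal waves.}

\begin{lem}\label{Lbil}
Let $\lambda_1,\lambda_2$ be branches and $q\ge2$. Suppose that $|\xi|\le k$ and $|\nabla\lambda_1(\xi)-\nabla\lambda_2(\zeta)|\ge\sigma$ for all $\xi\in\operatorname{supp}\widehat\varphi_1$, $\zeta\in\operatorname{supp}\widehat\varphi_2$. Then
\[
\big\|e^{-it\lambda_1(D)}\varphi_1\cdot e^{-it\lambda_2(D)}\varphi_2\big\|_{L^qL^2}\lesssim\sigma^{-\frac1q}k^{\frac d2-\frac1q}\|\varphi_1\|\|\varphi_2\|.
\]
\end{lem}

\begin{proof}
The case $q=\infty$ is Bernstein's inequality, so it suffices to take $q=2$. By Plancherel and Cauchy-Schwarz, the square of the constant is bounded by a multiple of
\[
\sup_{\tau,\zeta}\int\delta\big(\tau-\lambda_1(\xi)-\lambda_2(\zeta-\xi)\big)\,d\xi,
\]
with the integral restricted to the supports. Split the domain according to which partial derivative of the argument is at least $\sigma/\sqrt d$ in modulus, and integrate in that variable first. The zeros on each line are isolated, hence bounded in number. The integral is therefore $O(\sigma^{-1}k^{d-1})$.
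\end{proof}

\noindent\textbf{(3) A product estimate.}

\begin{lem}\label{Lprod}
If $G$ is smooth, $G(0)=0$ and $\|U\|_{H^N}$ is small, then
\[
\|\fm(D)\nabla^{N-1}(G(U)\nabla U)\|\lesssim\|U\|_{H^N}\|\fm(D)\nabla^NU\|.
\]
The same holds without $\fm(D)$.
\end{lem}

\begin{proof}
Without $\fm(D)$ this is Moser's inequality. With it, the left side is bounded by a multiple of
\[
\|\nabla^N(G(U^l)\nabla U^l)\|+\Lambda\|G(U)\nabla U-G(U^l)\nabla U^l\|_{H^{N-1}}.
\]
This is $\lesssim\|U\|_{H^N}(\|\nabla^{N+1}U^l\|+\Lambda\|U^h\|_{H^N})$, which proves the claim.
\end{proof}

\section{Energy Estimates}

\subsection{High-frequency estimate}

The usual error in the top-order energy identity has time integral of size $X^3/\e$, which is too large. The next lemma avoids integrating it.

\begin{lem}\label{Lhi}
If $X$ is small, then $X_{\rm hi}\lesssim\|U_0\|_{H^N}+X_{\rm lo}$.
\end{lem}

\begin{proof}
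Let $E_0=\sum_{|\beta|=N}\langle A^0(V)\partial^\beta V,\partial^\beta V\rangle$. Apply $A^0\partial^\beta(A^0)^{-1}$ to \eqref{normal} and pair with $\partial^\beta V$. Since $\|V\|_{W^{2,\infty}}+\|\partial_tV\|_{L^\infty}\lesssim\|U\|_{H^N}$, symmetry and Moser's inequalities bound the first-order terms by $C\|U\|_{H^N}\|\nabla^NV\|^2$.

As $A^0$ is block diagonal, the viscous terms are paired with $\partial^\beta V_2$ only. After one integration by parts, they differ from their constant coefficient principal part by
\[
O\big(\e\|U\|_{H^N}(\|\nabla^{N+1}V_2\|+\|\nabla^NV\|)^2\big).
\]
Strong ellipticity gives
\begin{equation}\label{E0}
\frac{dE_0}{dt}+c\e\|\nabla^{N+1}V_2\|^2\lesssim\|U\|_{H^N}\|\nabla^NV\|^2.
\end{equation}

Next write $\partial_tV+iA(D)V=F$, where $F=G(U)\nabla U+\e(0,F_2)$, $G(0)=0$, and
\[
\|\nabla^{N-1}F_2\|\lesssim\|\nabla^{N+1}V_2\|+X\|\nabla^NV\|.
\]
Put $\mathcal D=\|\fm(D)\nabla^NU\|$. Lemma \ref{Lprod} and $\e\fm\le2$ give
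\[
\|\fm(D)\nabla^N(V-U)\|\lesssim X\mathcal D,\qquad
\|\fm(D)\nabla^{N-1}F\|\lesssim X\mathcal D+\|\nabla^{N+1}V_2\|+X\|\nabla^NV\|.
\]
Let $E_1=-\langle iw(D)K(D)\nabla^NV,\nabla^NV\rangle$. Apply \eqref{comp} to $\widehat U$, and use the first of these bounds to pass to $V$. We get
\[
\frac{dE_1}{dt}+c\e\mathcal D^2\lesssim\e\|\nabla^{N+1}V_2\|^2+\e\mathcal D\,\|\fm(D)\nabla^{N-1}F\|.
\]
For a small fixed $\gamma>0$, the energy $E=E_0+\gamma E_1\sim\|\nabla^NU\|^2$ therefore satisfies $E'+c\e\mathcal D^2\lesssim X\|\nabla^NU\|^2$.

Add $XE$ to both sides. Since $\e\mathcal D^2\gtrsim\e^{-1}\|U^h\|_{H^N}^2$, the contribution of $U^h$ to the right side can be absorbed:
\[
E'+XE+c\e^{-1}\|U^h\|_{H^N}^2\lesssim X\|\nabla^NU^l\|^2.
\]
The integrating factor $e^{Xt}$ gives $E\lesssim E(0)+X_{\rm lo}^2$. Direct integration gives the same bound for $\|U^h\|_{L^2H^N}^2$, because
\begin{equation}\label{diss}
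\|U^l\|_{L^\infty H^N}+\e^{\frac12}\|\nabla U^l\|_{L^2H^N}\lesssim X_{\rm lo}.
\end{equation}
This proves the lemma.
\end{proof}

\subsection{Low-frequency estimate}

\begin{lem}\label{Llin}
Let $k\le\Lambda$. Then $\|P_kU_\lin\|_k\lesssim\|P_kU_0\|$, and
\[
\|P_k(U-U_\lin)\|_k\lesssim F_k:=\sup\Big|\int_0^T\langle\mathcal F(U),\phi\rangle\,dt\Big|,
\]
where the supremum is over constrained $\phi=P_k\phi$ with $\|\phi\|_k\le1$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{decay} and $[P_kU_\lin]_I\le\int_I\|\e B(D)P_kU_\lin\|\,dt$.

For $I\in\mathcal I_k$ with left endpoint $t_I$, let
\[
G_I(t)=\int_{t_I}^te^{-i(t-s)A(D)}P_k\mathcal F(U)\,ds.
\]
Choose points $t_j$ in each $I$, and let $\varphi_{I,j}$ be the increments of $e^{itA(D)}G_I$. Test $\mathcal F(U)$ against $\phi=\sum1_{[t_j,t_{j+1})}e^{-itA(D)}\varphi_{I,j}$. The pairing equals $\sum\|\varphi_{I,j}\|^2$, while $\|\phi\|_k^2\lesssim\sum\|\varphi_{I,j}\|^2$. Hence $\sum_I\|G_I\|_{V(I)}^2\lesssim F_k^2$.

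Let $\mathcal L=iA(D)+\e B(D)$. On $I$ we have
\[
\int_{t_I}^te^{-(t-s)\mathcal L}P_k\mathcal F(U)\,ds=G_I(t)-\int_{t_I}^te^{-(t-s)\mathcal L}\e B(D)G_I\,ds,
\]
which has norm $\lesssim\|G_I\|_{V(I)}$. Number the intervals consecutively and put $u=P_k(U-U_\lin)$. By \eqref{decay} and the equation,
\[
\sup_{I_j}\|u\|\lesssim\sum_{i\le j}e^{-c(j-i)}\|G_{I_i}\|_{V(I_i)},\qquad[u]_I\le[G_I]_I+C\sup_I\|u\|.
\]
Young's inequality in $\ell^2$ completes the proof.
\end{proof}

For constrained functions $u_i=P_{k_i}u_i$, $i=1,2,3$, let $k_-=\min k_i$, $k_+=\max k_i$, and
\[
\mathcal Q_I(u_1,u_2,u_3)=\int_I\langle Q^j(u_1,u_2),\partial_ju_3\rangle\,dt.
\]
The trilinear estimate that we need does not involve $\e$:
\begin{equation}\label{tri}
|\mathcal Q_I(u_1,u_2,u_3)|\lesssim k_3\,|I|^\theta\,k_+^{2\theta-1}k_-^{\frac d2-\theta}\prod_{i=1}^3\|u_i\|_{V(I)}.
\end{equation}

\begin{lem}\label{Llo}
Suppose that $\frac12<\theta<1$ and \eqref{tri} holds, or that $\theta=1$. If $X$ is small and $X\le\e^{1/2}$, then
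\[
\Big(\sum_{k\le\Lambda}\langle k\rangle^{2N}F_k^2\Big)^{\frac12}\lesssim\e^{-\theta}X^2.
\]
\end{lem}

\begin{proof}
Write $\mathcal F(U)=-\partial_j(Q^j(U^l,U^l)+R^j)$.

\medskip
\noindent\textbf{Estimate of $R$.} Since $k\|\phi\|_{L^2L^2}\le\e^{-1/2}$, its contribution is at most $C\e^{-1/2}\|R^l\|_{L^2H^N}$, where $R^l$ is the low-frequency part of $R$. Replacing $U$ by $U^l$ in $\mathcal F$ changes $R^l$ by $O(X\|U^h\|_{H^N})$ in $H^N$. In the viscous term this uses $\e\Lambda\le2$ to recover one derivative. What is left is bounded in $H^N$ by
\[
\|U^l\|_{L^\infty}^2\|U^l\|_{H^N}+\e X\|\nabla U^l\|_{H^N}\lesssim(X^2+\e X)\|\nabla U^l\|_{H^N}.
\]
By \eqref{diss} and $X\le\e^{1/2}$, we get $\|R^l\|_{L^2H^N}\lesssim X^2$.

If $\theta=1$, the quadratic term can be treated in the same way, since $\|Q^j(U^l,U^l)\|_{H^N}\lesssim X\|\nabla U^l\|_{H^N}$ for $d\ge2$.

\medskip
\noindent\textbf{Estimate of $Q$ for $\theta<1$.} Put $a_k=\|P_kU^l\|_k$ and $\gamma=\frac d2-\theta>0$. Apply \eqref{tri} to $P_{k_1}U^l$, $P_{k_2}U^l$ and $\phi$ on each $I\in\mathcal I_{k_+}$. The coefficient in \eqref{tri} is at most $\e^{-\theta}k_-^\gamma$.

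The form vanishes unless the two largest frequencies are comparable. We sum over $I$ with these two factors in $\ell^2$ and the third in $\ell^\infty$. This gives the bound
\[
\e^{-\theta}\Big(\sum_{k_1\lesssim k}k_1^\gamma a_{k_1}\sum_{k_2\sim k}a_{k_2}+k^\gamma\sum_{k_1\sim k_2\gtrsim k}a_{k_1}a_{k_2}\Big)
\lesssim\e^{-\theta}\Big(X\sum_{k_2\sim k}a_{k_2}+\frac{k^\gamma X^2}{\langle k\rangle^{2N}}\Big).
\]
Multiply by $\langle k\rangle^N$ and take the $\ell^2$ norm.
\end{proof}

\subsection{Relative energy and norm inflation}

For the lower bounds in Theorems \ref{T2} and \ref{T3} we use conservation of the inviscid energy.

\smallskip
\noindent\textbf{(H4)} There is a smooth $\eta$ with $\eta(0)=0$, $D\eta(0)=0$ and $D^2\eta(0)>0$, such that $\langle D\eta(U),\partial_jf^j(U)\rangle=0$ for all small constrained $U\in H^N$.

\begin{lem}\label{Lrel}
Assume \textup{(H4)}. Let $U,\bar U$ be constrained and small in $H^N$, with the same data. Suppose that $U$ solves \eqref{sys}, and put $\mathcal R=\partial_t\bar U+\partial_jf^j(\bar U)$. Then
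\[
\|(U-\bar U)(t)\|\lesssim\exp\Big(C\int_0^t\|\nabla\bar U\|_{L^\infty}ds\Big)\int_0^t\big(\|\mathcal R\|+\e\|U\|_{H^N}\big)ds.
\]
\end{lem}

\begin{proof}
Let $Y=U-\bar U$ and $\mathcal H=\int(\eta(U)-\eta(\bar U)-D\eta(\bar U)\cdot Y)\,dx\sim\|Y\|^2$. Use the identity in (H4) at $U$, at $\bar U$, and differentiated at $\bar U$ in the direction $Y$. This gives
\[
\mathcal H'=\big\langle D\eta(\bar U),\partial_j\big(f^j(U)-f^j(\bar U)-Df^j(\bar U)Y\big)\big\rangle+O\big(\|Y\|(\|\mathcal R\|+\e\|U\|_{H^N})\big).
\]
Integrate by parts and apply Gronwall's inequality.
\end{proof}

\begin{lem}\label{Linf}
Assume \textup{(H4)}. In some orthonormal coordinates, let $\lambda(\xi)$ be a simple eigenvalue of $A(\xi)$ near $e_1$, with smooth unit eigenvector $r(\xi)\in\cN(\xi)$. Put $r_0=r(e_1)$ and $v=\nabla\lambda(e_1)$. Suppose that $\Gamma:=r_0\cdot Q^1(r_0,r_0)\ne0$, and that for $\xi$ near $e_1$ with $\xi_1=1$,
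\begin{equation}\label{flat}
|\lambda(\xi)-v\cdot\xi|\lesssim\sum_{j\ge2}|\xi_j|^{\ell_j},\qquad\sigma:=\sum_{j\ge2}\frac1{\ell_j}<2.
\end{equation}
Then norm inflation occurs at index $1-\frac\sigma2$.
\end{lem}

\begin{proof}
\textbf{The profile.} Let $a_0=a_1(y_1)a_2(y_2,\dots,y_d)\in C_c^\infty$, where $a_1\not\equiv0$, $0\le a_2\le1$, and $a_2=1$ on a ball. The solution of
\[
\partial_sa+\Gamma\partial_1(a^2)=0,\qquad a(0)=a_0,
\]
is smooth until a finite time $s_*$. At that time $\partial_1a$ blows up on every line over the ball, so $\|\partial_1^2a(s)\|\to\infty$. Given $R\ge1$, fix $s_1<s_*$ and $k_0$ with
\begin{equation}\label{big}
\|1_{|D_1|\le k_0}\partial_1^2a(s_1)\|\ge4R\|a_0\|_{H^N}.
\end{equation}
Given a small $\gamma>0$, choose an even $\chi\in C_c^\infty(\{\xi_1\ne0\})$, $0\le\chi\le1$, such that $\tilde a=\chi(D_y)a$ satisfies on $[0,s_1]$
\[
\|\tilde a-a\|_{H^N}+\|\partial_s\tilde a+\Gamma\partial_1(\tilde a^2)\|+\|(1-\chi(D_y))\partial_1(\tilde a^2)\|\le\gamma.
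\]

\textbf{The approximate solution.} For a large constant $M$, put
\begin{gather*}
\alpha=M\e,\qquad\beta=\alpha\e^{-\sigma/2}=M\e^{1-\sigma/2},\\
s=\alpha t,\qquad y_1=x_1-v_1t,\qquad y_j=\e^{1/\ell_j}(x_j-v_jt)\quad(j\ge2).
\end{gather*}
The $L^2_x$ norm is $\e^{-\sigma/2}$ times the $L^2_y$ norm. Extend $\lambda$ as an odd function and $r$ as an even function to a conic neighborhood of $\pm e_1$, and let $\Pi=r\otimes r$. With $D=D_x$, define $\bar U=U_1+U_2$ by
\begin{gather*}
U_1=\alpha r(D)\tilde a,\qquad J=\chi(D_y)\partial_jQ^j(U_1,U_1),\\
U_2=i(A(D)-\lambda(D))^{-1}(I-\Pi(D))J.
\end{gather*}
On the Fourier supports we have $|\xi_1|\sim_\chi1$ and $\xi_j=O_\chi(\e^{1/\ell_j})$. Thus, for small $\e$, these are well defined real constrained Schwartz functions. As $\e\to0$ with $\chi$ and $M$ fixed, we have in every Sobolev norm in $y$
\[
U_1=\alpha(r_0\tilde a+o(1)),\qquad\partial_jQ^j(U_1,U_1)=\alpha^2\big(Q^1(r_0,r_0)\partial_1(\tilde a^2)+o(1)\big),
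\]
and $U_2,\ \partial_sU_2=O_\chi(\alpha^2)$. By \eqref{flat}, $\lambda-v\cdot\xi=O_\chi(\e)$ on the supports. The corrector $U_2$ cancels $(I-\Pi(D))J$. Hence, in $L^2_y$,
\[
\mathcal R=\alpha^2r(D)\partial_s\tilde a+\Pi(D)J+(1-\chi(D_y))\partial_jQ^j(U_1,U_1)+O_\chi(\e\alpha+\alpha^3).
\]
For small $\e$ it follows that
\[
\|\mathcal R\|_{L^2_x}\le\big(C\gamma+C_\chi M^{-1}+o(1)\big)\alpha\beta,\qquad\|\nabla\bar U\|_{L^\infty}\le C_a\alpha.
\]
Here $C_a$ depends on $a$ and $s_1$, but not on $\gamma$, $\chi$ or $M$.

\textbf{Conclusion.} Take $U_0=\bar U(0)$, so that $0<\|U_0\|_{H^N}\le2\beta\|a_0\|_{H^N}$. Suppose that $\|U(t)\|_{H^N}$ never reaches $R\|U_0\|_{H^N}$. Since $\beta\to0$, the solution then exists up to $t=s_1/\alpha$. At that time Lemma \ref{Lrel} gives
\[
\|U-\alpha r_0a\|_{L^2_x}\le C_a\big(\gamma+(C_\chi+R)M^{-1}+o(1)\big)\beta.
\]
Choose $\gamma$, then $M$, so that the right side is at most $k_0^{-2}\beta\|a_0\|_{H^N}$ for all small $\e$. By \eqref{big},
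\[
\|\partial_1^2U\|\ge(4R-1)\beta\|a_0\|_{H^N}>R\|U_0\|_{H^N},
\]
a contradiction.
\end{proof}

\section{Proof of the main theorems}

\subsection{Closing the bootstrap}

\begin{lem}\label{Lboot}
The index $1$ is admissible, and so is every $\theta\in(\frac12,1)$ for which \eqref{tri} holds.
\end{lem}

\begin{proof}
The function $e^{itA(D)}U$ is $C^1$ with values in $L^2$. Therefore $X_{\rm hi}$ and $X_{\rm lo}$ are finite and continuous in $T$, and they are $O(\|U_0\|_{H^N})$ at $T=0$.

Let $\|U_0\|_{H^N}\le\delta\e^\theta$. Under (BA1) and (BA2) we have $X\le2M^2\delta\e^\theta$. If $M^2\delta$ is small, Lemmas \ref{Lhi}--\ref{Llo} give
\[
X_{\rm lo}\le C(1+M^4\delta)\|U_0\|_{H^N},\qquad X_{\rm hi}\le C(1+M)\|U_0\|_{H^N}.
\]
Taking $M$ large and then $\delta$ small improves both assumptions by a factor $2$. Hence the solution is global, and \eqref{stab} follows from \eqref{diss} and (BA1).

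Lemmas \ref{Llin} and \ref{Llo} give \eqref{close} for $|\xi|\le\Lambda$. For $|\xi|>\Lambda$, Duhamel's formula and \eqref{decay} give the better bound $C\e\sup_t\|\mathcal F(U)\|\lesssim\e X^2$.
\end{proof}

It remains to verify \eqref{tri}. From now on $\|u_i\|_{V(I)}=1$. Splitting into branches expresses $k_3^{-1}\mathcal Q_I$ as a finite sum of integrals of products of three waves of norm $O(1)$. We call one factor of frequency $k_-$ the \emph{low} factor, and the other two the \emph{high} factors. A term is \emph{$q$-good} if the product of the low factor and one high factor has $L^qL^2$ norm $O(k_-^{d/2-1/q})$.

By H\"older's inequality, a $q$-good term with $q>2$ contributes at most
\begin{equation}\label{good}
Ck_3|I|^{1-\frac1q}k_-^{\frac d2-\frac1q},
\end{equation}
which satisfies \eqref{tri} with $\theta=1-\frac1q$. By Lemma \ref{Ltr}, a term is $q$-good in each of two cases:
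\begin{itemize}
\item[(a)] \eqref{str} holds on the Fourier support of the low factor;
\item[(b)] the group velocities $\nabla\lambda$ of the low factor and of one high factor are uniformly separated, so that Lemma \ref{Lbil} applies.
\end{itemize}

\subsection{Proof of Theorem \ref{T1}}

\noindent\textbf{Sufficiency.} Assume \eqref{null}, and take $q$ from Lemma \ref{Lstr}. The interaction of three waves on the same flat branch vanishes. If the three branches are flat but not all equal, then (b) applies. If one factor is dispersive, put it in $L^qL^\infty$ and the others in $L^\infty L^2$. Altogether,
\[
|\mathcal Q_I|\lesssim k_3|I|^{1-\frac1q}k_+^{\frac d2-\frac1q}.
\]
Bernstein's inequality also gives $|\mathcal Q_I|\lesssim k_3|I|k_-^{d/2}$. Take the geometric mean of these bounds, with weight $\frac{2q}{qd+2}\in(0,1)$ on the first. The result is exactly \eqref{tri} with
\[
\theta=\frac{qd}{qd+2}<1,
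\]
and Lemma \ref{Lboot} applies.

\medskip
\noindent\textbf{Necessity.} Suppose that \eqref{null} fails for some $v$. Let $\Pi_v(\xi)$ be the orthogonal projection on $E_v(\xi)$; it is real and even in $\xi$. By polarization there is a real $Z=\Pi_v(D)Z\in L^2$ with compact Fourier support such that
\[
Z_1:=\Pi_v(D)\partial_jQ^j(Z,Z)\ne0.
\]
Let $U_0=\alpha Z$ with $\e\le\alpha\ll1$. By \eqref{E0} and the $L^2$ estimate for \eqref{duh}, we have $\frac d{dt}(E_0+\|U\|^2)\lesssim\|U\|_{H^N}^3$. Thus $\|U\|_{H^N}\lesssim\alpha$ for $t\le t_0/\alpha$, if $t_0$ is small. Duhamel's formula for $e^{-itA(D)}$ now gives
\[
\|U-\alpha Z(\cdot-vt)\|_{H^1}\lesssim\alpha^2t,\qquad\|U_\lin-\alpha Z(\cdot-vt)\|\lesssim\e\alpha t.
\]
Insert the first bound into the same formula and apply $\Pi_v(D)$. In $L^2$,
\[
\Pi_v(D)(U-U_\lin)=-\alpha^2t\,Z_1(\cdot-vt)+O(\alpha^3t^2+\alpha^3t+\e\alpha t).
\]
At $t=t_0/\alpha$ the norm is at least $\alpha t_0\big(\|Z_1\|-C(t_0+\alpha+\e/\alpha)\big)$. This proves the last assertion of the theorem. Taking $\alpha=C_0\e$ and $\e\to0$ contradicts \eqref{close} for every $\theta<1$. \qed

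\subsection{Proof of Theorem \ref{T2}}

Write $U=(\varrho,m,h)$ and $\xi=(\xi',\xi_3)$. We use the inner product $c_s^2\varrho\tilde\varrho+m\cdot\tilde m+h\cdot\tilde h$, which amounts to the normalization $A^0(0)=I$. Here $\cN(\xi)=\{h\cdot\xi=0\}$, and (H1) is immediate.

The usual form of \eqref{mhd} in the variables $(\rho,u,H)$ gives (H2), with $A^0=\operatorname{diag}(p'/\rho,\rho I,I)$. Its last equation is
\[
\partial_tH+u\cdot\nabla H+H\dv u-H\cdot\nabla u=\e\mu_3\Delta H,
\]
which propagates $\dv H=0$. The physical energy minus its affine part gives (H4). Finally,
\begin{equation}\label{Amhd}
A(\xi)U=\big(m\cdot\xi,\ (c_s^2\varrho+h_3)\xi-\xi_3h,\ (m\cdot\xi)e_3-\xi_3m\big),
\end{equation}
so (H3) holds. The quadratic flux $\xi_jQ^j(U,U)$ equals $(0,Q_m,Q_h)$, where
\begin{equation}\label{Qmhd}
\begin{aligned}
Q_m&=(m\cdot\xi)m-(h\cdot\xi)h+\tfrac12\big(p''(1)\varrho^2+|h|^2\big)\xi,\\
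Q_h&=(m\cdot\xi)h-(h\cdot\xi)m-\varrho\big((m\cdot\xi)e_3-\xi_3m\big).
\end{aligned}
\end{equation}

On $\cN(\xi)$ there are two flat Alfv\'en roots $\pm\xi_3$, with eigenvectors $(0,m,\mp m)$, $m\parallel e_3\times\xi$. The other four are the fast and slow magnetosonic roots $\pm\lambda_f,\pm\lambda_s$ of
\begin{equation}\label{disp}
\tau^4-(1+c_s^2)|\xi|^2\tau^2+c_s^2|\xi|^2\xi_3^2=0,
\end{equation}
where $\lambda_f>0$ and $\lambda_s=c_s\xi_3|\xi|/\lambda_f$.

Setting $\tau=1$ gives the slowness surface $\Sigma$, whose geometry is classical \cite{Li}. In the coordinates $r=|\xi'|$, $z=\xi_3$ it is
\begin{equation}\label{Sigma}
r^2=\frac{(z^2-z_-^2)(z^2-z_+^2)}{z_T^2-z^2},
\end{equation}
where $z_-=\min(1,c_s^{-1})$, $z_+=\max(1,c_s^{-1})$ and $z_T^2=z_-^2+z_+^2$. The fast sheet is $|z|\le z_-$. The two slow sheets are $z_+\le\pm z<z_T$, and $r\to\infty$ as $|z|\to z_T$. Put $c_T=1/z_T<1$. The implicit function theorem in \eqref{Sigma} gives, near the plane $\xi_3=0$,
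\begin{equation}\label{slow}
\lambda_s=c_T\xi_3+\frac{\xi_3^3}{|\xi'|^2}\,\psi\Big(\frac{\xi_3^2}{|\xi'|^2}\Big),\qquad\psi\text{ analytic},\quad\psi(0)>0.
\end{equation}

Let $q=\frac{12}5$ if $c_s\ne1$, and let $q\in(2,\frac{12}5]$ be arbitrary if $c_s=1$.

\begin{lem}\label{Lmhd}
Estimate \eqref{str} holds for fast waves, and for slow waves in each fixed cone $|\xi_3|\ge\vartheta_1|\xi|$. For slow waves with $|\xi_3|\sim\vartheta|\xi|$, it holds with the additional factor $\vartheta^{\frac12-\frac3q}$, uniformly in $\vartheta$.
\end{lem}

\begin{proof}
We first examine the meridian \eqref{Sigma}, as a quartic curve in the whole $(r,z)$ plane. Let $c_s\ne1$. Where $r\ne0$, the curve is a graph $r(z)$, so its tangent is not a line $z=\text{const}$. Every other line crosses both slow branches and meets the quartic at most four times, counted with multiplicity. Hence $r''\ne0$ on the fast sheet, and $|r''|+|r'''|\ne0$ on the slow sheets. At the poles $r=0$, the Gaussian curvature is nonzero by \eqref{Sigma}.

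If $c_s=1$, then $r=|z^2-1|(2-z^2)^{-1/2}$. This function is smooth up to $z=\pm1$ from each side, and $|r''|=6(2-z^2)^{-5/2}\ne0$.

Consider a compact piece of $\Sigma$ on which $r(z)$ is smooth. The Fourier transform of a smooth axisymmetric density on it has the form
\[
\int\chi(z)\,r(z)J_0(|x'|r(z))\,e^{ix_3z}\,dz.
\]
Write $J_0(s)=\sum_\pm a_\pm(s)e^{\pm is}$, with symbols $a_\pm$ of order $-\frac12$. The amplitudes $r\,a_\pm(|x'|r)$ have supremum and variation $O(\langle x'\rangle^{-1/2})$. If $|x'|\ll|x|$, integration by parts gives $O(|x|^{-1})$. Otherwise van der Corput's lemma gives $O(|x|^{-1/2-1/3})$, and $O(|x|^{-1})$ when $c_s=1$. Near the poles for $c_s\ne1$, stationary phase gives $O(|x|^{-1})$. In all cases the bound is $O(|x|^{-2/q})$.

In the integral in \eqref{TT}, with a smooth cutoff in $|\lambda|$, write $\xi=s\omega$ with $\omega\in\Sigma$ and $s\sim1$. Use the preceding bound if $|x|\gtrsim|t|$, and integrate by parts in $s$ if $|x|\ll|t|$. This proves the first assertion.

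For small $\vartheta$ and $k=1$, put $\xi_3=\vartheta\zeta$. Up to linear terms, \eqref{slow} turns the phase into $-t\vartheta^3\zeta^3|\xi'|^{-2}(\psi(0)+O(\vartheta^2))$. The Hessian of $|\xi'|^{-2}$ on $\R^2\setminus\{0\}$ is nondegenerate. Stationary phase in $\xi'$ therefore bounds the integral in \eqref{TT} by
\[
C\vartheta(1+\vartheta^3|t|)^{-1}\le C\vartheta^{1-\frac6q}|t|^{-\frac2q}.
\]
This proves the second assertion.
\end{proof}

Slow waves near the plane disperse too weakly for \eqref{str}. For $c_s\neq1$, Alfv\'en waves also fail to be transversal to one magnetosonic family near the axis. In both situations \eqref{Qmhd} has a cancellation that makes up for the loss.

\begin{lem}\label{Ltri}
For \eqref{mhd}, estimate \eqref{tri} holds with $\theta=1-\frac1q$.
\end{lem}

\begin{proof}
Fix a small $\vartheta_0$, and define two groups of waves. The group $\mathcal S$ consists of the branch $\lambda_s$ with $|\xi_3|\le\vartheta_0|\xi|$. The group $\mathcal A$ consists of the Alfv\'en branch $\xi_3$ and, if $c_s\ne1$, of the magnetosonic root that equals $\xi_3$ on the axis, restricted to $|\xi'|\le\vartheta_0|\xi|$.

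We claim that group velocities stay away from $c_Te_3$ outside $\mathcal S$, and away from $e_3$ outside $\mathcal A$. By homogeneity, $\nabla\lambda=c_Te_3$ implies $\lambda=c_T\xi_3$, and then \eqref{disp} forces $\xi_3=\lambda=0$. Similarly, $\nabla\lambda=e_3$ forces $\xi'=0$ or $\xi_3=\lambda=0$, and the second case is excluded by \eqref{slow}. For $c_s\ne1$ all six roots are smooth on the unit sphere, and compactness proves the claim. For $c_s=1$ we add that the normals of $\Sigma$ near the axis, and so the magnetosonic group velocities there, have horizontal part bounded below.

Choose $\vartheta_1$ small in terms of $\vartheta_0$. If the low factor is fast, or slow with $|\xi_3|\ge\vartheta_1|\xi|$, then (a) applies. Otherwise its group velocity equals $\pm e_3$ or is close to $\pm c_Te_3$. The two signs are treated alike, and we take the plus sign. If a high factor lies outside the corresponding group, then (b) applies. Two cases remain.

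\medskip
\noindent\textbf{Case 1: the low factor is an Alfv\'en wave and all factors lie in $\mathcal A$.} Let
\[
\mathcal Z=\{(0,m,-m):m_3=0\}.
\]
The Alfv\'en eigenvectors lie in $\mathcal Z$. For $c_s\ne1$, $\mathcal Z$ is the whole eigenspace of $A(\xi)$ for the eigenvalue $\xi_3$ on the axis. So the magnetosonic unit eigenvectors in $\mathcal A$ lie within $O(\vartheta(\xi))$ of $\mathcal Z$, where $\vartheta(\xi)=|\xi'|/|\xi|$.

Split each $u_i$ into its projection $(0,m^{(i)},-m^{(i)})$ on $\mathcal Z$ and a remainder. By \eqref{Qmhd}, the three projections contribute
\[
\frac12\int_I\big\langle m^{(1)}\cdot m^{(2)},\dv m^{(3)}\big\rangle\,dt.
\]
The divergence vanishes on the Alfv\'en branch and has symbol $O(k_3\vartheta)$ on the magnetosonic one. Thus every nonzero term contains $\vartheta(D)$ applied to a magnetosonic wave of norm $O(1)$. This wave is a high factor.

By \eqref{disp}, its root is
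\[
\lambda=\xi_3+\frac{|\xi'|^2}{2(1-c_s^2)\xi_3}+O\Big(\frac{|\xi'|^4}{|\xi_3|^3}\Big),
\]
so $|\nabla\lambda-e_3|\gtrsim\vartheta$. Decompose this wave dyadically in $\vartheta$ and apply Lemma \ref{Lbil}. Since $\sum\vartheta^{1-1/q}<\infty$, the term is $q$-good.

\medskip
\noindent\textbf{Case 2: all factors lie in $\mathcal S$.} Now let $\vartheta(\xi)=|\xi_3|/|\xi|$ and $\mathcal Z=\{m'=h'=0\}$. A slow unit eigenvector is orthogonal to both Alfv\'en eigenvectors, so $m,h\perp e_3\times\xi$. It also satisfies $h\cdot\xi=0$ and $m\cdot\xi=\lambda_s\varrho$. Hence it lies within $O(\vartheta)$ of $\mathcal Z$.

By \eqref{Qmhd}, $Q^j(\mathcal Z,\mathcal Z)\perp\mathcal Z$ for $j=1,2$. So the three projections on $\mathcal Z$ interact only through $\partial_3u_3$. Again every term contains $\vartheta(D)$ applied to a wave of norm $O(1)$. Decompose that wave dyadically in $\vartheta$.

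If it is the low factor, Lemma \ref{Lmhd} gives the coefficient $\vartheta^{\frac32-\frac3q}$. If it is a high factor, split the low factor at the angle $c\vartheta$, with $c$ small. The larger angles again give $\vartheta^{\frac32-\frac3q}$, by Lemma \ref{Lmhd}. For the smaller angles, \eqref{slow} shows that the two values of $\partial_3\lambda_s$ differ by $\gtrsim\vartheta^2$. Lemma \ref{Lbil} then gives $\vartheta^{1-\frac2q}$. Both exponents are positive because $q>2$. The sums converge, and the term is $q$-good.
\end{proof}

By Lemmas \ref{Lboot} and \ref{Ltri}, the index $\frac7{12}$ is admissible, and so is every $\theta>\frac12$ when $c_s=1$.

\medskip
\noindent\textbf{Lower bound.} Let $\omega$ be a unit vector with $\omega'\ne0$ and $\omega_3\ne0$. Each magnetosonic root $\lambda$ is then a simple nonzero eigenvalue of $A(\omega)$. Its eigenvector $(\varrho,m,h)$ has $\varrho\ne0$. Otherwise \eqref{Amhd} would give $m\cdot\omega=h_3=0$, and then $\lambda^2=\omega_3^2$. From \eqref{Amhd} and \eqref{Qmhd},
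\[
\Gamma=\lambda\varrho\big(|m|^2+\tfrac12p''(1)\varrho^2+\tfrac12|h|^2\big)\ne0.
\]
Taylor's formula gives \eqref{flat} with $\ell_2=\ell_3=2$. Lemma \ref{Linf} yields norm inflation at index $\frac12$, which settles the case $c_s=1$.

Let $c_s\ne1$. On the slow sheet, $r(z)$ is concave near $z_+$ and tends to infinity at $z_T$. It therefore has an inflection point. Take its direction as the first coordinate axis, with the second axis in the meridian plane and the third normal to that plane. In these coordinates $\partial_2^2\lambda_s(e_1)=0$, by homogeneity and the vanishing curvature of the meridian. Also $\lambda_s$ is even in the third coordinate. Thus \eqref{flat} holds with $\ell_2=3$ and $\ell_3=2$. Lemma \ref{Linf} gives norm inflation at index $1-\frac12(\frac13+\frac12)=\frac7{12}$. \qed

\subsection{Proof of Theorem \ref{T3}}

The form $D^2W(I)(G,G)$ differs from $c_2^2|G|^2+(c_1^2-c_2^2)(\operatorname{tr}G)^2$ by a quadratic form that vanishes on rank-one matrices. Such a form is a null Lagrangian and does not affect \eqref{el}. So we may assume $D^2W(I)>0$.

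Then (H1), (H2) and (H4) hold with $U=V=(G,u)$, $A^0=\operatorname{diag}(D^2W,I)$, and $\eta$ equal to $\frac12|u|^2+W(I+G)$ minus its affine part. On $\cN(\xi)=\{G=a\otimes\xi\}$ the eigenvalues are $\pm c_1|\xi|$ and $\pm c_2|\xi|$. Every eigenvector there has $u\ne0$, which is (H3).

These branches have the decay $|t|^{-1}$ of the wave equation in $\R^3$, so \eqref{str} holds for every $q>2$. By (a) every term is $q$-good, and Lemma \ref{Lboot} shows that every $\theta>\frac12$ is admissible.

Finally, $c_1|\xi|$ is a simple eigenvalue. Its coefficient $\Gamma$ in the direction $\omega$ is a nonzero multiple of $D^3W(I)(\omega\otimes\omega)^3$. Lemma \ref{Linf} with $\ell_2=\ell_3=2$ completes the proof. \qed

\end{document}
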